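\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\n}[1]{\Vert #1\Vert}
\newcommand{\lra}[1]{\langle #1\rangle}
\newcommand{\gin}{g^{\mathrm{in}}}
\newcommand{\glo}{g_{\mathrm{lo}}}
\newcommand{\Pz}{\mathbf{P}_0}
\newcommand{\Po}{\mathbf{P}_1}

\begin{document}

\title[Critical stability for the hard-sphere Boltzmann equation]{Global stability of the Maxwellian for the hard-sphere Boltzmann equation at the scaling-critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the global Maxwellian is asymptotically stable for the hard-sphere Boltzmann equation in $\R^3$ under small perturbations in $L_v^2(L_x^2\cap L_x^3)$ that keep the distribution nonnegative. In particular, such perturbations generate unique global solutions when they are small in $L_v^2H_x^{1/2}$, whereas the recent theorem of Chen, Shen and Zhang requires $L_v^2H_x^s$ with $s>1$. The index $\frac12$ is optimal: for $s<\frac12$, global existence in this setting fails for arbitrarily small smooth data. We also prove norm inflation in $L_v^2H_x^s$ for $0<s\le1$, which settles the endpoint $s=1$.
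\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A dilute gas of hard spheres filling the whole space is described by the Boltzmann equation
\begin{equation}\label{eq:B}
(\pa_t+v\cdot\nabla_x)F=Q^+(F,F)-F\,A[F],\qquad F|_{t=0}=F^{\mathrm{in}},
\end{equation}
for a density $F(t,x,v)\ge0$ on $[0,\infty)\times\R^3\times\R^3$. The gain term and the collision frequency are
\begin{align*}
Q^+(F,G)(v)&=\int_{\R^3}\int_{\mathbb S^2}|(u-v)\cdot\omega|\,F(v^*)G(u^*)\,d\omega\,du,\\
A[F](v)&=2\pi\int_{\R^3}|u-v|F(u)\,du,
\end{align*}
with $u^*=u+[(v-u)\cdot\omega]\omega$ and $v^*=v-[(v-u)\cdot\omega]\omega$. The equation is invariant under $F\mapsto\lambda F(\lambda t,\lambda x,v)$, so the critical spaces in $x$ are $L^3$ and $\dot H^{1/2}$.

For large data, DiPerna and Lions \cite{DL} constructed global renormalized solutions, without uniqueness. Unique global solutions near a Maxwellian go back to Ukai \cite{Uka}, and the energy method in the whole space is developed by Guo in \cite{Guo}. Later work weakened the hypotheses on the perturbation, for instance to $B^{3/2}_{2,1}$ regularity in $x$ \cite{DLX}, to weighted $L^1_vL^\infty_x$ on the torus \cite{GMM}, and to bounded data of large amplitude \cite{DHWY,DW}. All these spaces control a supremum in $x$. See also \cite{HJKLP,Qi} for recent work on large or singular data.

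Dispersion allows one to go below $L^\infty_x$. T.~Chen, Denlinger and Pavlovi\'c \cite{CDP19} proved local well-posedness in $H^s_x$ for $s>1$. For $s<1$, the solution map is not uniformly continuous, as shown by X.~Chen and Holmer \cite{CH} for the constant kernel and by X.~Chen, Guo, Shen and Zhang \cite{CGSZ} for hard spheres. The work closest to the present one is that of X.~Chen, Shen and Zhang \cite{CSZ}, who carried both results over to the Maxwellian. They prove global stability and Lipschitz dependence in $L^2_vH^s_x$ for $s>1$, and failure of uniform continuity for $0\le s<1$. Their theorems do not cover $s=1$. Nor do they decide whether small data with $s\le1$ have global solutions that return to equilibrium.

Near vacuum, critical spaces have been reached. After Ars\'enio's use of Strichartz estimates \cite{Ars}, the papers \cite{CDP21,HJ,CSZ23,HJKL} bounded nonnegative solutions by solutions of the gain-only equation, following Kaniel and Shinbrot \cite{KS}. In particular, He, Jiang, Kuo and Liang \cite{HJKL} treat hard spheres with data small in a weighted $L^3_{x,v}$ space. See \cite{Nie} for critical spaces based on $L^1$. Comparison with the gain-only equation cannot give a global result near a Maxwellian, where stability comes from a cancellation between gain and loss. We show that the critical regularity can nevertheless be reached, and that it is the exact threshold for global existence.

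We keep the normalization of \cite{CSZ} and write
\[
\mu=e^{-2|v|^2},\qquad m=\mu^{1/2},\qquad F=\mu+mg.
\]
Put $\nu=A[\mu]\sim\lra v$, $a_g=A[mg]$ and $R_g=\nu+a_g=A[F]$, and let
\[
\Gamma^+(f,h)=m^{-1}Q^+(mf,mh),\qquad Kg=2\Gamma^+(m,g)-ma_g .
\]
For hard spheres $Q^+$ is symmetric. Hence, with $D=\pa_t+v\cdot\nabla_x$, equation \eqref{eq:B} becomes
\begin{equation}\label{eq:g}
(D+R_g)g=Kg+\Gamma^+(g,g),\qquad g|_{t=0}=\gin .
\end{equation}
Equivalently, $Dg+Lg=\Gamma(g,g)$, where $L=\nu-K$ and $\Gamma(g,g)=\Gamma^+(g,g)-a_gg$.

In mixed norms the variable written last is integrated first. The data will lie in the space $X$ with norm
\[
\n{g}_X=\n{g}_{L^2_{x,v}}+\n{g}_{L^2_vL^3_x}.
\]
For functions of $v$ we use the unit cubes $\mathcal C_n=n+[0,1)^3$ and set
\[
\n{f}_{\ell^2L^p}=\Big(\sum_{n\in\mathbb Z^3}\n{f}_{L^p(\mathcal C_n)}^2\Big)^{1/2},\qquad W=\ell^2L^{12/7},\qquad V=\ell^2L^6 .
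\]
Then $V\subset L^2\subset W$, $L^{12/7}\subset W$, and $\int|fh|\,dv\le\n f_W\n h_V$. Finally, let
\[
Y_T=L^4\big((0,T)\times\R^3_x;W\big),\qquad g^\#(t,x,v)=g(t,x+tv,v).
\]

\begin{definition}
A \emph{signed solution} on $[0,T]$ is a function $g\in Y_T$ with $\sup_{t\le T}\n{g(t)}_{L^2_{x,v}}<\infty$ such that, for a.e.\ $(x,v)$, the function $g^\#$ is absolutely continuous in $t$ and satisfies \eqref{eq:g}. It is a \emph{solution} if moreover $\mu+mg\ge0$. A \emph{global solution} is a solution on every $[0,T]$.
\end{definition}

The integrability conditions hold for every $g$ bounded in $L^2_vH^{3/4}_x$. We begin with the obstructions.

\begin{theorem}[Instability]\label{thm:inst}
Let $\ve>0$.
\begin{enumerate}
\item[(a)] Let $0\le s<\frac12$ and $2\le p<3$. There is $0\le\gin\in C_c^\infty(\R^6)$ with
\[
\n{\gin}_{L^2_vH^s_x}+\n{\gin}_{L^2_vL^p_x}\le\ve
\]
for which \eqref{eq:g} has no solution on $[0,\ve]$.
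\item[(b)] Let $0<s\le1$. There are a global solution $g$ with $0\le\gin\in C_c^\infty(\R^6)$ and a time $t\in(0,\ve)$ such that
\[
\n{\gin}_{L^2_vH^s_x}+\n{\gin}_X\le\ve,\qquad\n{g(t)}_{L^2_vH^s_x}\ge\ve^{-1}.
\]
\item[(c)] Let $0\le s<1$. There is $\gin\in C_c^\infty(\R^6)$ with $\n{\gin}_{L^2_vH^s_x}\le\ve$ that has no signed solution on $[0,1]$ satisfying $\sup_t\n{g(t)}_{L^2_{x,v}}+\n g_{Y_1}\le\ve^{-1}$.
\end{enumerate}
\end{theorem}

Our main result reaches the limit set by part (a).

\begin{theorem}[Global Stability]\label{thm:main}
There exist $\ve_0,C_0>0$ with the following property. If
\[
\mu+m\gin\ge0\qquad\text{and}\qquad\n{\gin}_X\le\ve_0,
\]
then \eqref{eq:g} has a unique global solution $g$. It belongs to $C([0,\infty);X)$ and satisfies
\begin{equation}\label{eq:main}
\sup_{t\ge0}\n{g(t)}_X+\n g_{Y_\infty}\le C_0\n{\gin}_X,\qquad\lim_{t\to\infty}\n{g(t)}_X=0 .
\end{equation}
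The map $\gin\mapsto g$ is continuous from this subset of $X$ into $L^\infty(0,\infty;X)$.

In particular, these conclusions hold if $\mu+m\gin\ge0$ and $\gin$ is small in $L^2_vH^{1/2}_x$.
\end{theorem}

The last assertion follows from $H^{1/2}(\R^3)\subset L^2\cap L^3$. Theorem \ref{thm:main} uses the same velocity weight as \cite[Theorem 1.2]{CSZ} and needs no derivative of the data. For nonnegative distributions with $\gin$ small in $L^2_vH^s_x$, the picture is now as follows.
\begin{center}
\begin{tabular}{c|l}
$0\le s<\frac12$ & global existence fails\\[2pt]
$\frac12\le s\le1$ & asymptotic stability in $X$, with norm inflation in $L^2_vH^s_x$\\[2pt]
$s>1$ & stability also in $L^2_vH^s_x$, by \cite{CSZ}
\end{tabular}
\end{center}

For $s>1$, the theorem of \cite{CSZ} propagates the Sobolev norm and allows $F$ to change sign. Theorem \ref{thm:main} does neither. Part (b) of Theorem \ref{thm:inst} shows that the first property is false for $0<s\le1$, and part (c) shows that the sign condition cannot be removed for $s<1$. Our counterexamples grow at large velocities and concern the Gaussian-weighted norms of $F-\mu$. They therefore do not contain the strong-weak statement of \cite[Theorem 1.1]{CSZ}.

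\subsection{Outline of the Proof}

Everything rests on the bound $\Gamma^+:W\times W\to V$ of Section \ref{sec:coll}, which gains local integrability and loses no velocity weight. Moment-preserving bounds for $Q^+$ in Lebesgue spaces appear in \cite{HJKL,AL}. The square summation over cubes used here is what returns the solution to $L^2_vL^3_x$. Differences of solutions are measured in a much weaker norm, introduced in Section \ref{sec:Z}.

For Theorem \ref{thm:inst}(a) we place a hot lump of density $\lambda^{-1}$ in a ball of radius $\lambda$. It is small in supercritical norms, but a fixed fraction of its particles collide. The spreading argument of Pulvirenti and Wennberg \cite{PW} then produces a tail at least as heavy as $m$. Loss of a Gaussian weight through heating was found by Lee, Park and Yun \cite{LPY} for the BGK model and, as $t\to\infty$, for the homogeneous Boltzmann equation. Parts (b) and (c) come from the loss term, as do the examples of \cite{CH,CGSZ,CSZ}. In place of their families of tubes we send a single fast beam through a slow cloud. In the limit the beam is multiplied by $e^{-\bar b}$, where $\bar b$ is a line integral of the density of the cloud.

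For Theorem \ref{thm:main}, the difficulty is that $a_g$ is unbounded, so the dissipation cannot absorb the loss term. Let $\rho(t,x)=\n{g(t,x,\cdot)}_W$. Where $\rho$ is small we use the coercivity of $L$. Where $\rho$ is not small we use only $R_g\ge0$, and the error is $O(\rho^4)$. The total error is thus $\n g_{Y_T}^4$, a power of a scale-invariant norm. To estimate that norm we subtract the low-frequency fluid part of $g$. The remainder solves a transport equation with nonnegative damping and a source in $L^2_{t,x}V$, so the Strichartz estimates for undamped transport apply globally in time. Controlling the source $Kg$ by the dissipation is an idea of \cite{CSZ}. Keeping the whole frequency $R_g$ as a damping is familiar from the large-amplitude theory \cite{DW}.

\section{Instability}

Sections \ref{sec:coll} and \ref{sec:Z} contain estimates used throughout the paper. Sections \ref{sec:tail} and \ref{sec:beam} describe the two growth mechanisms, and Section \ref{sec:pfinst} proves Theorem \ref{thm:inst}. Part (b) takes its solutions from Theorem \ref{thm:main}, whose proof uses only Sections \ref{sec:coll} and \ref{sec:Z}.

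\subsection{Collision Estimates}\label{sec:coll}

Set $y=u^*-u$, $z=v^*-u$ and $\eta=v-u$. Then $y\cdot z=0$ and $\eta=y+z$. In these variables $|\eta\cdot\omega|\,d\omega\,d\eta$ is Carleman's measure $d\Sigma=2\delta(y\cdot z)\,dy\,dz$, that is,
\begin{equation}\label{eq:Carl}
d\Sigma=\frac2{|y|}\,d\mathcal H^2_{y^\perp}(z)\,dy=\frac2{|z|}\,d\mathcal H^2_{z^\perp}(y)\,dz=\frac2{|\eta|}\,d\mathcal H^2_{S_\eta}(z)\,d\eta .
\end{equation}
Here $\mathcal H^2$ is area and $S_\eta$ is the sphere with diameter $[0,\eta]$. The measure is invariant under $y\mapsto-y$ and under the exchange of $y$ and $z$. The latter gives the symmetry of $Q^+$.

By conservation of energy,
\[
\Gamma^+(f,h)(v)=\iint|(u-v)\cdot\omega|\,m(u)f(v^*)h(u^*)\,d\omega\,du .
\]
Let $\Gamma^+_\circ$ be the larger operator obtained on replacing $m(u)$ by $m(u)^{1/2}$.

\begin{lemma}[Gain term estimates]\label{lem:gain}
We have
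\begin{align}
\n{\Gamma^+(f,h)}_V&\lesssim\n f_W\n h_W,\label{eq:gainV}\\
\n{\Gamma^+_\circ(f,h)}_{L^{4/3}}&\lesssim\n f_{L^1}\n h_{L^{4/3}}.\label{eq:gain43}
\end{align}
\end{lemma}

\begin{proof}
For nonnegative functions define
\[
\mathcal T(f_1,f_2,f_3)=\int_{\mathcal C_0}\int f_1(u+y)f_2(u+z)f_3(u+y+z)\,d\Sigma\,du .
\]
We claim that
\begin{equation}\label{eq:tri}
\mathcal T(f_1,f_2,f_3)\lesssim\prod_{i=1}^3\n{f_i}_{\ell^2L^{p_i}}\qquad\text{if }p_i\in[1,2],\quad\sum_{i=1}^3\frac1{p_i}=2 .
\end{equation}

\textbf{The local estimate.} Suppose that $f_1$ is supported in $\mathcal C_j$ and $f_2$ in $\mathcal C_k$. We first show that
\begin{equation}\label{eq:loc}
\mathcal T(f_1,f_2,f_3)\lesssim\lra j^{-1/2}\lra k^{-1/2}\prod_{i=1}^3\n{f_i}_{L^{p_i}} .
\end{equation}
All integrals in this step are restricted to $|y-j|\le2$ and $|z-k|\le2$. Write $[z]=\min(1,|z|)$, so that $[z]/|z|\sim\lra z^{-1}$. A plane or a sphere meets a ball of radius $r$ in a set of area $O(r^2)$. A dyadic decomposition in $|z|$ therefore gives, for every plane $P$ and every ball $B$ of radius $2$,
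\begin{equation}\label{eq:area}
\int_{P\cap B}\frac{d\mathcal H^2(z)}{[z]}\lesssim1,\qquad\int_{S_\eta\cap B}\frac{d\mathcal H^2(z)}{[z]}\lesssim[\eta].
\end{equation}

Let $(p_1,p_2,p_3)=(2,2,1)$, and fix $v=u+y+z$. By Cauchy--Schwarz, the first two forms of \eqref{eq:Carl}, and \eqref{eq:area},
\begin{align*}
\Big(\int f_1(v-z)f_2(v-y)\,d\Sigma\Big)^2&\le\int f_1(v-z)^2\frac{[z]}{[y]}\,d\Sigma\int f_2(v-y)^2\frac{[y]}{[z]}\,d\Sigma\\
&\lesssim\lra k^{-1}\n{f_1}_{L^2}^2\,\lra j^{-1}\n{f_2}_{L^2}^2 .
\end{align*}
Integration against $f_3(v)$ gives \eqref{eq:loc}.

Let $(p_1,p_2,p_3)=(1,2,2)$. Fix $u^*=u+y$ and replace $y$ by $-y$, so that now $|y+j|\le2$. The last two forms of \eqref{eq:Carl}, together with \eqref{eq:area} and $|\eta|\ge|y|$, give
\begin{align*}
\Big(\int f_2(u^*+\eta)f_3(u^*+z)\,d\Sigma\Big)^2&\le\int\frac{f_2(u^*+\eta)^2}{[z]}\,d\Sigma\int f_3(u^*+z)^2[z]\,d\Sigma\\
&\lesssim\lra j^{-1}\n{f_2}_{L^2}^2\,\lra k^{-1}\n{f_3}_{L^2}^2 .
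\end{align*}
This again yields \eqref{eq:loc}. The case $(2,1,2)$ is symmetric, and the multilinear Riesz--Thorin theorem gives the remaining exponents.

\textbf{Summation over cubes.} Let $\alpha_j=\n{f_1}_{L^{p_1}(\mathcal C_j)}$, $\beta_k=\n{f_2}_{L^{p_2}(\mathcal C_k)}$ and $\gamma_n=\n{f_3}_{L^{p_3}(|v-n|\le6)}$. Since $|y-\eta/2|=|\eta|/2$, a pair $(j,k)$ contributes only if $j$ lies in the set $E_n$ of lattice points within a fixed distance of $S_n$, where $n=j+k$. By \eqref{eq:loc} and Cauchy--Schwarz,
\[
\mathcal T(f_1,f_2,f_3)^2\lesssim\sum_{j,k}\alpha_j^2\beta_k^2\cdot\sum_n\gamma_n^2\sum_{j\in E_n}\frac1{\lra j\lra{n-j}} .
\]
A ball of radius $r\ge1$ contains $O(r^2)$ points of $E_n$, and $|j|+|n-j|\lesssim\lra n$ on $E_n$. Hence
\[
\sum_{j\in E_n}\frac1{\lra j\lra{n-j}}\lesssim\frac1{\lra n}\sum_{j\in E_n}\Big(\frac1{\lra j}+\frac1{\lra{n-j}}\Big)\lesssim1,
\]
which proves \eqref{eq:tri}.

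\textbf{Conclusion.} By translation, \eqref{eq:tri} holds with any $\mathcal C_n$ in place of $\mathcal C_0$. Since $\sum_n\sup_{\mathcal C_n}m^{1/2}<\infty$, the same bound holds for $\int\Gamma^+_\circ(f_1,f_2)f_3\,dv$. The exponents $(\frac{12}7,\frac{12}7,\frac65)$ give \eqref{eq:gainV} by duality. The exponents $(1,2,2)$ give $\n{\Gamma^+_\circ(f,h)}_{L^2}\lesssim\n f_{L^1}\n h_{L^2}$.

Finally, by \eqref{eq:Carl},
\[
\int_{\mathbb S^2}|\eta\cdot\omega|\,m(u^*)^{1/2}d\omega=\frac2{|\eta|}\int_{u+S_\eta}m^{1/2}d\mathcal H^2\lesssim\frac{[\eta]^2}{|\eta|}\le1 .
\]
Exchanging pre- and post-collisional velocities, we get $\n{\Gamma^+_\circ(f,h)}_{L^1}\lesssim\n f_{L^1}\n h_{L^1}$. Interpolation in $h$ proves \eqref{eq:gain43}.
\end{proof}

Let $K^+f=2\Gamma^+(m,f)+ma_f$, so that $|Kf|\le K^+|f|$. H\"older's inequality and \eqref{eq:gainV} give
\begin{equation}\label{eq:K}
|a_f(v)|\lesssim\nu(v)\n f_W,\qquad\n{Kf}_V+\n{K^+f}_V\lesssim\n f_W .
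\end{equation}
In particular, if $g\in Y_T$, then $R_g$, $Kg$ and $\Gamma^+(g,g)$ are integrable in time along almost every characteristic.

\subsection{$Z$-norm Estimates and a Comparison Principle}\label{sec:Z}

Write
\[
S(t)f=f(x-tv,v),\qquad\mathcal JH(t)=\int_0^tS(t-\tau)H(\tau)\,d\tau,\qquad\mathcal I_TH=\int_0^T|H^\#(t)|\,dt .
\]
If $(D+R)h=H$ with $R\ge0$, then integration along characteristics gives
\begin{equation}\label{eq:sign}
|h(t)|\le S(t)|h(0)|+\mathcal J|H|(t),\qquad\sup_{t\le T}|h^\#(t)|\le|h(0)|+\mathcal I_TH .
\end{equation}

For $T\le1$ define
\[
w=e^{-|x|-\frac{1+t}4|v|^2},\qquad\n h_{Z_T}=\n{wh}_{L^2_t(0,T;L^{4/3}_xL^1_v)} .
\]
Gaussian weights that weaken in time are a standard device, also used in \cite{CGSZ,CSZ}. Note that $\n h_{Z_T}\lesssim\n h_{L^2_{t,x,v}}$ and $\n m_{Z_T}<\infty$. Put
\[
\mathcal B(h,f)=\Gamma^+(|h|,|f|)+a_{|h|}|f| .
\]

\begin{lemma}[$Z$-norm estimates]\label{lem:Z}
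For $T\le1$,
\[
\n{\mathcal J\mathcal B(h,f)}_{Z_T}\lesssim\n f_{Y_T}\n h_{Z_T},\qquad\n{\mathcal J\mathcal B(h,m)}_{Z_T}\lesssim T^{1/2}\n h_{Z_T}.
\]
\end{lemma}

\begin{proof}
Let $\beta=\frac{1+t}4\in[\frac14,\frac12]$. Conservation of energy gives
\[
w\,\Gamma^+(|h|,|f|)\le\Gamma^+_\circ\big(w|h|,e^{-\beta|v|^2}|f|\big).
\]
We also have $e^{-|x|}a_{|h|}\lesssim\lra v\n{wh}_{L^1_v}$ and $\n{\lra ve^{-|v|^2/4}f}_{L^{4/3}_v}\lesssim\n f_W$. Thus, by \eqref{eq:gain43},
\begin{equation}\label{eq:Bpt}
\n{w\mathcal B(h,f)}_{L^{4/3}_v}\lesssim\n{wh}_{L^1_v}\n f_W .
\end{equation}

For $0<\tau\le t\le1$,
\[
\frac{w(t,x,v)}{w(t-\tau,x-\tau v,v)}\le e^{\tau(|v|-|v|^2/4)}\lesssim\min\big(1,\tau^{-1/2}\lra v^{-1}\big).
\]
The substitution $v\mapsto x-\tau v$ and Minkowski's inequality give the dispersive bound $\n{S(\tau)f}_{L^{4/3}_xL^1_v}\le\tau^{-3/4}\n f_{L^1_xL^{4/3}_v}$. Since $\lra v^{-1}\in L^4$, we also have $\n{\lra v^{-1}S(\tau)f}_{L^{4/3}_xL^1_v}\lesssim\n f_{L^{4/3}_{x,v}}$. Therefore $\n{(w\mathcal JH)(t)}_{L^{4/3}_xL^1_v}$ is bounded by a constant times each of
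\[
\int_0^t\tau^{-3/4}\n{(wH)(t-\tau)}_{L^1_xL^{4/3}_v}\,d\tau,\qquad\int_0^t\tau^{-1/2}\n{(wH)(t-\tau)}_{L^{4/3}_{x,v}}\,d\tau .
\]

By \eqref{eq:Bpt} and H\"older's inequality,
\[
\n{w\mathcal B(h,f)}_{L^{4/3}_tL^1_xL^{4/3}_v}\lesssim\n h_{Z_T}\n f_{Y_T},\qquad\n{w\mathcal B(h,m)}_{L^2_tL^{4/3}_{x,v}}\lesssim\n h_{Z_T}.
\]
The first claim follows because convolution with $\tau^{-3/4}$ maps $L^{4/3}_t$ to $L^2_t$, by the Hardy--Littlewood--Sobolev inequality. The second follows from Young's inequality.
\end{proof}

\begin{lemma}[Comparison]\label{lem:comp}
Let $g$ be a solution on $[0,T]$ and $F=\mu+mg$. Let $M(t,v)\ge0$ be a $C^1$ function with $\pa_tM\ge Q^+(M,M)$ and $F(0)\le M(0)$. Then $F\le M$ on $[0,T]$.
\end{lemma}

\begin{proof}
Let $h=(F-M)_+/m$ and $F_1=\min(F,M)$. Since $0\le h\le m+|g|$, the $Z$-norm of $h$ is finite. We have
\[
D(F-M)\le Q^+(F,F)-Q^+(F_1,F_1)=Q^+(mh,F+F_1)\le2Q^+(mh,F).
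\]
Hence $h\le2\mathcal J\mathcal B(h,m)+2\mathcal J\mathcal B(h,g)$. By Lemma \ref{lem:Z}, $h=0$ on $[0,T']$ as soon as $T'$ and $\n g_{Y_{T'}}$ are small. Finitely many intervals of this kind cover $[0,T]$, and we repeat the argument on each.
\end{proof}

\subsection{Creation of Gaussian Tails}\label{sec:tail}

The next lemma is a local version of the lower bounds in \cite{PW,Mou}, proved by their method. We write $B_r$ for the ball of radius $r$ about the origin.

\begin{lemma}\label{lem:tail}
Let $0<T_1\le1$. Suppose that $F\ge0$ solves \eqref{eq:B} along almost every characteristic on $[0,T_1]$, that $A[F]\le C_1\lra v$, and that $F(0)\ge1$ on $B_3\times B_1$. Then there is $C_2\ge1$, depending only on $T_1$ and $C_1$, such that
\[
F\ge e^{-C_2\lra v^2}\qquad\text{a.e.\ on }[T_1/2,T_1]\times B_1\times\R^3 .
\]
\end{lemma}

\begin{proof}
For $r\ge1$ and $0<\xi\le\frac14$ we claim that
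\begin{equation}\label{eq:spread}
Q^+(1_{B_r},1_{B_r})(v)\gtrsim\xi^5\qquad\text{if }|v|\le\sqrt2(1-\xi)r .
\end{equation}
Scaling produces a factor $r^4\ge1$, so we may take $r=1$. By \eqref{eq:Carl}, the velocities $v^*,u^*$ are $\frac{u+v}2\pm\frac{|u-v|}2\sigma$, with measure $\frac12|u-v|\,d\sigma\,du$. If $|u|\le\xi/2$ and $|\sigma\cdot v|\le\xi|v|$, both have length at most
\[
|u|+\tfrac12\big|v\pm|v|\sigma\big|\le\tfrac\xi2+(1-\xi)\sqrt{1+\xi}\le1 .
\]
These pairs $(u,\sigma)$ have measure $\gtrsim\xi\int_{|u|\le\xi/2}|u-v|\,du\gtrsim\xi^5$, which proves \eqref{eq:spread}.

Set $\xi_n=2^{-n-2}$, $\tau_n=4^{-n-1}T_1$, $t_n=\sum_{j<n}\tau_j$, $r_0=1$ and $r_{n+1}=\sqrt2(1-\xi_n)r_n$. Then $t_n\le T_1/3$, the sequence $r_n$ increases, $\frac122^{n/2}\le r_n\le2^{n/2}$, and $\tau_nr_{n+1}\le2^{-n-1}$. We show by induction that $F\ge\alpha_n$ a.e.\ on
\[
\Omega_n=[t_n,T_1]\times B_{1+2^{-n}}\times B_{r_n}
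\]
for suitable $\alpha_n>0$. Dropping the gain term gives $\alpha_0=e^{-2C_1}$.

Follow a characteristic backward from a point of $\Omega_{n+1}$ for a time $\tau_n$. It stays in $[t_n,T_1]\times B_{1+2^{-n}}$, and the integral of $A[F]$ along it is at most $2C_1$. By Duhamel's formula and \eqref{eq:spread}, we may take $\alpha_{n+1}=c\,\tau_n\xi_n^5\alpha_n^2$. Thus
\[
2^{-n-1}\log\alpha_{n+1}\ge2^{-n}\log\alpha_n-C(n+1)2^{-n},
\]
and so $\alpha_n\ge e^{-C'2^n}$. If $r_{n-1}<|v|\le r_n$, then $2^n\le8|v|^2$. The lemma follows.
\end{proof}

\subsection{Attenuation of a Fast Beam}\label{sec:beam}

Fix $0\le\theta\in C_c^\infty(B_1)$ with $2\pi\int m\theta\,dv=1$. For real $b,\phi\in C_c^\infty(\R^3)$ and integers $N\ge2$, let
\[
\gin_N=b(x)\theta(v)+\phi(x)\theta(v-Ne_1),\qquad\bar b(x)=\int_0^1b(x+re_1)\,dr .
\]

\begin{lemma}\label{lem:beam}
Let $g_N$ be signed solutions on $[0,1]$ with data $\gin_N$, and suppose that $\sup_t\n{g_N(t)}_{L^2_{x,v}}+\n{g_N}_{Y_1}$ is bounded in $N$. Then, for every $s\ge0$,
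\[
\liminf_{N\to\infty}\n{g_N(1/N)}_{L^2_vH^s_x}\ge e^{-\nu_0}\n\theta_{L^2}\n{e^{-\bar b}\phi}_{H^s},\qquad\nu_0=2\pi\int\mu\,dv .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:gainV} and \eqref{eq:K}, the functions $H_N=Kg_N+\Gamma^+(g_N,g_N)$ are bounded in $L^2((0,1)\times\R^6)$. We have
\[
g_N(t)=S(t)\gin_N+\mathcal J(H_N-\nu g_N)(t)-\mathcal J(a_{g_N}g_N)(t).
\]
After multiplication by $\lra vm$, the second term is $O(t^{1/2})$ in $L^1_vL^2_x$ and the third is $O(t)$ in $L^1_{x,v}$. The first tends to $\lra vm\,b\theta$ in $L^1_vL^2_x$, uniformly for $t\le1/N$. Hence
\[
d_N(t,x):=\int\lra um(u)\,|g_N(t,x,u)-b(x)\theta(u)|\,du\longrightarrow0\quad\text{in }L^1_x+L^2_x,
\]
uniformly for $t\le1/N$.

Let $v=Ne_1+\xi$ with $\xi\in B_1$. Since $\big||v-u|-N\big|\le1+|u|$,
\[
|N^{-1}R_{g_N}(t,x,v)-\nu_0-b(x)|\lesssim d_N(t,x)+N^{-1}.
\]
Consequently
\[
\int_0^1\big|N^{-1}R_{g_N}^\#(r/N,x,v)-\nu_0-b(x+re_1)\big|\,dr\longrightarrow0
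\]
in $L^1_{\mathrm{loc}}$, as a function of $(x,\xi)$.

Solving \eqref{eq:g} along characteristics gives
\[
\Big|g_N^\#(1/N,x,v)-e^{-\int_0^{1/N}R_{g_N}^\#dt}\phi(x)\theta(\xi)\Big|\le e^{\int_0^{1/N}|R^\#_{g_N}|dt}\,\mathcal I_{1/N}H_N,
\]
and $\n{\mathcal I_{1/N}H_N}_{L^2}\lesssim N^{-1/2}$. Thus $g_N^\#(1/N,x,Ne_1+\xi)$ converges locally in measure to $e^{-\nu_0-\bar b(x)}\phi(x)\theta(\xi)$. Being bounded in $L^2(\R^3\times B_1)$, it also converges weakly there. The claim follows from weak lower semicontinuity and the translation invariance of the $H^s_x$ norm.
\end{proof}

\subsection{Proof of Instability}\label{sec:pfinst}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:inst}}]
\textbf{Part (a).} Fix $\chi\in C_c^\infty(\R^3)$ with $0\le\chi\le1$ and $\chi=1$ on $B_3$. For $\Lambda\ge1$ and $0<\lambda\le\Lambda^{-3}$, let
\[
\gin=\lambda^{-1}\Lambda^{-3}\chi(x/\lambda)\chi(v/\Lambda)\,m^{-1}.
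\]
The norms in (a) are at most $C_\Lambda(\lambda^{\frac12-s}+\lambda^{\frac3p-1})$, which tends to $0$ with $\lambda$. If $F=\mu+mg$ solves \eqref{eq:B}, so does
\[
\widetilde F(t,x,v)=\lambda\Lambda^3F(\lambda t/\Lambda,\lambda x,\Lambda v).
\]
Moreover $\chi(x)\chi(v)\le\widetilde F(0)\le C_*e^{-\lra v^2}$, with $C_*$ independent of $\lambda$ and $\Lambda$.

Let $M=C_*e^{-(1-\kappa t)\lra v^2}$ and $T_1=1/(2\kappa)$. On $[0,T_1]$ we have $A[M]\le C_1\lra v$, where $C_1\ge1$ depends only on $C_*$. With $\kappa=C_1$,
\[
Q^+(M,M)=M\,A[M]\le\kappa\lra v^2M=\pa_tM .
\]
Let $C_2$ be the constant of Lemma \ref{lem:tail} for these $T_1$ and $C_1$, and choose $\Lambda=C_2^{1/2}$. Then take $\lambda$ so small that the data have the required size and $t_*:=\lambda T_1/\Lambda\le\ve$.

Suppose that $g$ is a solution on $[0,\ve]$. Lemma \ref{lem:comp}, applied to $M$ in the original variables, shows that $\widetilde F\le M$ on $[0,T_1]$. So Lemma \ref{lem:tail} applies to $\widetilde F$. It gives $F\ge e^{-C_2}m$, that is,
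\[
g\ge e^{-C_2}-m\qquad\text{a.e.\ on }[t_*/2,t_*]\times B_\lambda\times\R^3 .
\]
This contradicts $g(t)\in L^2_{x,v}$.

\textbf{Part (b).} Write $x=(x_1,x')$. Fix nonnegative $\zeta_1,\zeta_2\in C_c^\infty(\R)$ such that $\zeta_1=1$ on $[-1,2]$ and $\zeta_2\not\equiv0$ is supported in $[-1,1]$. Take
\[
b=\zeta_1(x_1)b_0(x'),\qquad\phi=\zeta_2(x_1)\phi_0(x').
\]
Then $e^{-\bar b}\phi=\zeta_2\,e^{-b_0}\phi_0$, and $\n{\zeta_if}_{H^s(\R^3)}\sim\n f_{H^s(\R^2)}$ for $f=f(x')$.

Let $\delta>0$ be small and $\Lambda>0$ large. Points have zero $H^1$ capacity in the plane. Hence there is $0\le\phi_0\in C_c^\infty(\R^2)$ with $\n{\phi_0}_{H^1}\le\delta$ and $\phi_0=\Lambda$ on some disc. Choose a smooth $\psi\ge0$ supported in this disc with $\n\psi_{L^2}=1$, and put
\[
b_0=\delta n^{-s}\psi(x')(1+\cos nx_2)\ge0 .
\]
As $n\to\infty$, we have $\n{b_0}_{H^s}\to\delta/\sqrt2$ and $\n{b_0}_{L^2\cap L^3}\to0$. The remainder $e^{-b_0}-1+b_0$ is $O(n^{-2s})$ in $L^2$ and $O(n^{1-2s})$ in $H^1$, hence $O(n^{-s})$ in $H^s$. Since $e^{-b_0}\phi_0=\phi_0+\Lambda(e^{-b_0}-1)$, for large $n$ we obtain
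\[
\n{e^{-b_0}\phi_0}_{H^s}\ge\tfrac12\Lambda\delta-\delta,\qquad\sup_N\big(\n{\gin_N}_{L^2_vH^s_x}+\n{\gin_N}_X\big)\lesssim\delta .
\]
The data $\gin_N$ are nonnegative. For small $\delta$, Theorem \ref{thm:main} provides global solutions satisfying the hypothesis of Lemma \ref{lem:beam}. Choosing $\delta$, $\Lambda$, $n$ and $N$, in this order, proves (b).

\textbf{Part (c).} Keep the product form of $b$ and $\phi$. Take $\phi_0=-b_0=\delta r^{s-1}\psi(x'/r)$ for a fixed nonzero $0\le\psi\in C_c^\infty(\R^2)$. Then $\n{\gin_N}_{L^2_vH^s_x}\lesssim\delta$ uniformly in $N$ and $r\le1$, and we fix $\delta$ so that this norm is at most $\ve$. Since $s<1$, we have $\n{e^{-b_0}\phi_0}_{L^2}\to\infty$ as $r\to0$. If every $\gin_N$ had a signed solution with the bound in (c), then Lemma \ref{lem:beam} with exponent $0$ would contradict that bound for small $r$.
\end{proof}

\section{Critical Global Stability}

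Section \ref{sec:diss} proves an energy inequality whose error is controlled by the $Y_T$ norm. Section \ref{sec:disp} contains the dispersive estimates and the local theory. Section \ref{sec:pfmain} combines them to prove Theorem \ref{thm:main}. Implicit constants do not depend on $T$.

\subsection{Dissipation Estimates for Unbounded Perturbations}\label{sec:diss}

Let $\Pz$ be the orthogonal projection of $L^2_v$ onto $\ker L=\operatorname{span}\{m,v_im,|v|^2m\}$, and let $\Po=1-\Pz$. Write $\n f_\nu=\n{\nu^{1/2}f}_{L^2_v}$. We use the following classical facts \cite{CIP,Guo}: both $Lf$ and $\Gamma(f,f)$ are orthogonal to $\ker L$, and there is $c_0>0$ such that
\begin{equation}\label{eq:coer}
\lra{Lf,f}\ge c_0\n{\Po f}_\nu^2\qquad\text{whenever }\n f_\nu<\infty .
\end{equation}

\begin{lemma}[Dissipation estimates]\label{lem:diss}
Let $g\in C([0,T];X)$ be a solution, and set
\[
E=\n{g(0)}_{L^2_{x,v}}+\n g_{Y_T}^2 .
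\]
Then
\begin{equation}\label{eq:diss}
\sup_{t\le T}\n{g(t)}_{L^2_{x,v}}+\n{\Po g}_{L^2_{t,x}W}+\Big\Vert\frac{|\nabla_x|}{\lra{\nabla_x}}\Pz g\Big\Vert_{L^2_{t,x,v}}\lesssim E .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{The microscopic part.} The function $\rho=\n g_W$ belongs to $L^2_{t,x}\cap L^4_{t,x}$. By \eqref{eq:gainV} and \eqref{eq:K},
\begin{equation}\label{eq:rough}
\int|g|\big(|Kg|+|\Gamma^+(g,g)|\big)\,dv\lesssim\rho^2+\rho^3\in L^1_{t,x}.
\end{equation}
Multiply \eqref{eq:g} by $g$, integrate along each characteristic, and then integrate in $(x,v)$. Since $R_g\ge0$, we find that $R_gg^2\in L^1_{t,x,v}$ and
\begin{equation}\label{eq:enid}
\tfrac12\n{g(t)}_{L^2_{x,v}}^2+\int_0^t\!\!\int\mathfrak d\,dx\,d\tau=\tfrac12\n{g(0)}_{L^2_{x,v}}^2,
\end{equation}
where $\mathfrak d=\int\big(R_gg^2-gKg-g\Gamma^+(g,g)\big)dv$. We claim that, for a.e.\ $(t,x)$,
\begin{equation}\label{eq:ptw}
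\mathfrak d\ge c\n{\Po g}_W^2-C\rho^4 .
\end{equation}

Let $\delta_0>0$ be a small absolute constant. Suppose first that $\rho\le\delta_0$. Then $R_g\ge\nu/2$ by \eqref{eq:K}, so $\n g_\nu<\infty$ at almost every such point, and
\[
\mathfrak d=\lra{Lg,g}-\lra{\Gamma^+(g,g)-a_g\Pz g-a_g\Po g,\Po g}.
\]
We have $\n{\Pz g}_\nu\lesssim\rho$. Hence \eqref{eq:coer}, \eqref{eq:gainV} and \eqref{eq:K} give
\[
\mathfrak d\ge(c_0-C\rho)\n{\Po g}_\nu^2-C\rho^2\n{\Po g}_\nu,
\]
which implies \eqref{eq:ptw} if $\delta_0$ is small enough.

Suppose now that $\rho>\delta_0$. We discard $R_gg^2\ge0$ and use \eqref{eq:rough} to get $\mathfrak d\ge-C(\rho^2+\rho^3)$. Also $\n{\Po g}_W^2\lesssim\rho^2$. Both $\rho^2$ and $\rho^3$ are $O(\rho^4)$ on this set, so \eqref{eq:ptw} holds here too. Inserting it in \eqref{eq:enid} bounds the first two terms of \eqref{eq:diss}.

\textbf{The macroscopic part.} We use an interaction functional in the manner of \cite{Kaw,Duan}. We give the details because only the $W$ norm of $\Po g$ is available. Let $\Pi$ be the orthogonal projection onto the space of functions $p(v)m$ with $p$ a polynomial of degree at most $3$. For $\psi$ in this space,
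\[
|\lra{v\Po g,\psi}|+|\lra{L\Po g,\psi}|\lesssim\n{\Po g}_W,\qquad|\lra{\Gamma(g,g),\psi}|\lesssim\rho^2,
\]
with absolutely convergent integrals. So the equation
\[
\pa_tg+v\cdot\nabla_x\Pz g=-v\cdot\nabla_x\Po g-L\Po g+\Gamma(g,g)
\]
may be tested against $\psi$, in the sense of distributions in $(t,x)$.

Let $U(t,k)$ and $U_1(t,k)$ be the Fourier transforms in $x$ of $\Pz g$ and $\Pi\Po g$. With $e=k/|k|$, put $\mathsf A=\Pz(v\cdot e)\Pz$ and $\mathsf B=\Po(v\cdot e)\Pz$. Applying $\Pz$ and $\Pi-\Pz$ gives the finite-dimensional system
\begin{equation}\label{eq:mom}
\pa_tU+i|k|\mathsf AU=|k|r_1,\qquad\pa_tU_1+i|k|\mathsf BU=\lra kr_2 .
\end{equation}
By Plancherel's theorem and the first part of the proof, $r:=|r_1|+|r_2|+|U_1|$ satisfies $\n r_{L^2_{t,k}}\lesssim E$.

Let $\mathsf P$ be the orthogonal projection onto the span of $m$, and define
\[
J=\operatorname{Re}\lra{i\mathsf BU,U_1}+\kappa\operatorname{Re}\lra{i\mathsf A\mathsf PU,U}.
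\]
Since $\mathsf A$ is symmetric, \eqref{eq:mom} gives
\begin{equation}\label{eq:J}
\pa_tJ+|k|q(U)\lesssim\lra kr|U|+|k|r^2,
\end{equation}
where
\[
q(U)=|\mathsf BU|^2+\kappa\big(\operatorname{Re}\lra{\mathsf A\mathsf PU,\mathsf AU}-|\mathsf P\mathsf AU|^2\big).
\]

The polynomial $(v\cdot e)(\alpha+\beta\cdot v+\gamma|v|^2)$ is a combination of $1,v,|v|^2$ only if $\beta=0$ and $\gamma=0$. Hence $|\mathsf BU|\gtrsim|U-\mathsf PU|$. Since $\mathsf P\mathsf A\mathsf P=0$ and $\mathsf Am=(v\cdot e)m\ne0$, the expression multiplied by $\kappa$ is at least $c|\mathsf PU|^2-C|U-\mathsf PU|^2$. These constants do not depend on $e$, by rotation invariance. We fix $\kappa>0$ so small that $q(U)\gtrsim|U|^2$.

Multiplying \eqref{eq:J} by $|k|\lra k^{-2}$ and using Young's inequality, we get
\[
\frac{|k|}{\lra k^2}\pa_tJ+c\frac{|k|^2}{\lra k^2}|U|^2\le Cr^2 .
\]
We have $\int|J|\,dk\lesssim\n{g(t)}_{L^2_{x,v}}^2\lesssim E^2$. Integration in $(t,k)$ therefore bounds the last term of \eqref{eq:diss}.
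\end{proof}

\subsection{Dispersive Estimates and Local Solutions}\label{sec:disp}

We need one non-endpoint case of the Strichartz estimates of Castella and Perthame \cite{CP}, namely $\n{S(t)f}_{L^{8/3}_{t,x}L^{8/5}_v}\lesssim\n f_{L^2_{x,v}}$. Applied to $|f|^{3/2}$ and to $|f|^{3/4}$, it gives
\begin{equation}\label{eq:Str}
\n{S(t)f}_{L^4_{t,x}L^{12/5}_v}\lesssim\n f_{L^3_{x,v}},\qquad\n{S(t)f}_{L^2_{t,x}L^{6/5}_v}\lesssim\n f_{L^{3/2}_{x,v}} .
\end{equation}

\begin{lemma}[Dispersive estimates]\label{lem:disp}
For every $T>0$,
\[
\n{S(t)f}_{Y_\infty}\lesssim\n f_{L^2_vL^3_x},\qquad\n{\mathcal I_TH}_{L^2_vL^3_x}+T^{-1/2}\n{\mathcal I_TH}_{L^2_{x,v}}\lesssim\n H_{L^2((0,T)\times\R^3;V)} .
\]
\end{lemma}

\begin{proof}
Let $\varphi(v)=\n{f(\cdot,v)}_{L^3_x}$ and write $f=\varphi^{1/3}f_1$, with $f_1=0$ where $\varphi=0$. Then $\n{\varphi^{1/3}}_{L^6}=\n\varphi_{L^2}^{1/3}$ and $\n{f_1}_{L^3_{x,v}}=\n\varphi_{L^2}^{2/3}$. Since $\frac7{12}=\frac16+\frac5{12}$,
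\[
\n{S(t)f}_W\le\n{S(t)f}_{L^{12/7}_v}\le\n\varphi_{L^2}^{1/3}\n{S(t)f_1}_{L^{12/5}_v},
\]
and the first estimate follows from \eqref{eq:Str}.

By duality, the second inequality of \eqref{eq:Str} gives $\n{\mathcal I_TH}_{L^3_{x,v}}\lesssim\n H_{L^2_{t,x}L^6_v}$. Applying this on each velocity cube, we obtain
\[
\n{\mathcal I_TH}_{L^2_vL^3_x}^2\le\sum_n\n{\mathcal I_TH}_{L^3(\R^3\times\mathcal C_n)}^2\lesssim\sum_n\n H_{L^2_{t,x}L^6(\mathcal C_n)}^2=\n H_{L^2_{t,x}V}^2 .
\]
The $L^2_{x,v}$ bound is Cauchy--Schwarz in time.
\end{proof}

As in \cite{KS,CDP21}, local solutions are constructed below a positive majorant.

\begin{proposition}[Local solutions]\label{prop:loc}
Solutions of \eqref{eq:g} are uniquely determined by their data. Moreover, there are $\ve_1,T_0\in(0,1]$ with the following property. For every $G_0\ge0$ with $\n{G_0}_X\le\ve_1$, there is $G\in X$ such that each datum with $|\gin|\le G_0$ and $\mu+m\gin\ge0$ has a solution $g\in C([0,T_0];X)$ with $|g^\#|\le G$. Any two of these solutions satisfy
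\begin{equation}\label{eq:weakLip}
\n{g_1-g_2}_{Z_{T_0}}\lesssim\n{\gin_1-\gin_2}_{L^2_{x,v}} .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{The majorant.} Consider the equation
\[
G=G_0+\mathcal I_{T_0}\big(K^+S(t)G+\Gamma^+(S(t)G,S(t)G)\big),\qquad G\ge0 .
\]
By Lemma \ref{lem:disp}, \eqref{eq:gainV} and \eqref{eq:K}, the linear term has norm $O(T_0^{1/2})$ on $X$ and the bilinear term is bounded on $X$. For small $\ve_1$ and $T_0$, the contraction principle gives a solution with $\n G_X\le2\ve_1$.

\textbf{The iteration.} Let $\mathcal S$ be the set of $g$ on $[0,T_0]\times\R^6$ such that $|g^\#|\le G$ and $\mu+mg\ge0$. It is closed under a.e.\ convergence, hence complete in the $Z_{T_0}$ norm. Its elements satisfy $\n g_{Y_{T_0}}\lesssim\ve_1$. For $g\in\mathcal S$, define $\tilde g$ by solving, along characteristics,
\[
(D+R_g)\tilde g=Kg+\Gamma^+(g,g),\qquad\tilde g(0)=\gin .
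\]
By \eqref{eq:sign}, $|\tilde g^\#|\le G$. With $F=\mu+mg$ we also have $(D+R_g)(\mu+m\tilde g)=Q^+(F,F)\ge0$. Thus $\tilde g\in\mathcal S$.

For two inputs $g_1,g_2$, possibly with different data, put $h=g_1-g_2$ and $\tilde h=\tilde g_1-\tilde g_2$. Then
\begin{equation}\label{eq:diff}
(D+R_{g_1})\tilde h=Kh+\Gamma^+(h,g_1+g_2)-a_h\tilde g_2 .
\end{equation}
The right side is bounded in absolute value by $2\mathcal B(h,m)+\mathcal B(h,|g_1|+|g_2|+|\tilde g_2|)$. By \eqref{eq:sign} and Lemma \ref{lem:Z},
\begin{equation}\label{eq:contr}
\n{\tilde h}_{Z_T}\lesssim\n{\tilde h(0)}_{L^2_{x,v}}+\big(T^{1/2}+\n{g_1}_{Y_T}+\n{g_2}_{Y_T}+\n{\tilde g_2}_{Y_T}\big)\n h_{Z_T}.
\end{equation}

For small $\ve_1$ and $T_0$, the map $g\mapsto\tilde g$ is therefore a contraction. Its fixed point is a solution, and \eqref{eq:contr} gives \eqref{eq:weakLip}. By dominated convergence $g^\#\in C([0,T_0];X)$. Since $S(t)$ is a strongly continuous group of isometries of $X$, also $g\in C([0,T_0];X)$.

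\textbf{Uniqueness.} Inequality \eqref{eq:contr} holds for any two solutions, with $\tilde g_i=g_i$. If the data agree, it gives $g_1=g_2$ on any initial interval whose length and $Y$ norms are small. Finitely many repetitions cover the common interval of existence.
\end{proof}

\subsection{Proof of Global Stability}\label{sec:pfmain}

Let $\glo$ be the part of $\Pz g$ with spatial frequencies $|k|\le1$, and let $h=g-\glo$. Since $K\glo=\nu\glo$, equation \eqref{eq:g} becomes
\begin{equation}\label{eq:h}
(D+R_g)h=H,\qquad H=Kh+\Gamma^+(g,g)-a_g\glo-D\glo .
\end{equation}

\begin{lemma}[Closure estimate]\label{lem:close}
Let $g\in C([0,T];X)$ be a solution with $\n g_{Y_T}\le1$, and let $E$ be as in Lemma \ref{lem:diss}. Then
\begin{equation}\label{eq:hH}
\n h_{L^2_{t,x}W}+\n H_{L^2_{t,x}V}\lesssim E,\qquad\Big\Vert\sup_{t\le T}|h^\#|\Big\Vert_{L^2_vL^3_x}\lesssim\n{g(0)}_X+E .
\end{equation}
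Moreover, for an absolute constant $C_3\ge1$,
\begin{equation}\label{eq:close}
\sup_{t\le T}\n{g(t)}_X+\n g_{Y_T}\le C_3\big(\n{g(0)}_X+\n g_{Y_T}^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathbf c(t,x)\in\R^5$ be the coordinates of $\glo$ in a basis of $\ker L$. By \eqref{eq:diss} and the first equation of \eqref{eq:mom},
\[
\n h_{L^2_{t,x}W}+\n{\mathbf c}_{L^\infty_tL^2_x}+\n{\nabla_x\mathbf c}_{L^2_{t,x}}+\n{\pa_t\mathbf c}_{L^2_{t,x}}\lesssim E .
\]
Since $\mathbf c$ has bounded frequencies, it follows that $\glo$ is absolutely continuous along characteristics. This justifies \eqref{eq:h}.

The inequalities of Bernstein and Sobolev give $\n{\mathbf c}_{L^3_x}\lesssim\n{\mathbf c}_{L^2_x}$ and
\[
\n{\mathbf c}_{L^4_x}^4\le\n{\mathbf c}_{L^3_x}^2\n{\mathbf c}_{L^6_x}^2\lesssim\n{\mathbf c}_{L^2_x}^2\n{\nabla_x\mathbf c}_{L^2_x}^2 .
\]
Therefore
\begin{equation}\label{eq:lo}
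\n{\mathbf c}_{L^4_{t,x}}+\n{\glo}_{Y_T}+\sup_{t\le T}\n{\glo(t)}_X+\n{D\glo}_{L^2_{t,x}V}\lesssim E .
\end{equation}
By \eqref{eq:K}, $\n{a_g\glo}_V\lesssim\rho|\mathbf c|$. Together with \eqref{eq:gainV} and \eqref{eq:K}, this gives
\[
\n H_{L^2_{t,x}V}\lesssim E+\n g_{Y_T}^2+\n g_{Y_T}E\lesssim E .
\]
The second bound in \eqref{eq:hH} now follows from \eqref{eq:sign} and Lemma \ref{lem:disp}.

Since $|h(t)|\le S(t)\sup_{\tau\le T}|h^\#(\tau)|$, the first estimate of Lemma \ref{lem:disp} yields
\[
\sup_{t\le T}\n{h(t)}_{L^2_vL^3_x}+\n h_{Y_T}\lesssim\n{g(0)}_X+E .
\]
Adding \eqref{eq:lo} and the $L^2_{x,v}$ bound in \eqref{eq:diss} proves \eqref{eq:close}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
\textbf{Global existence.} Uniqueness is part of Proposition \ref{prop:loc}. Let $C_0=2C_3$, and choose $\ve_0$ with $C_0^2\ve_0<1$ and $C_0\ve_0\le\ve_1/2$. We may assume $\gin\ne0$.

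The function $T\mapsto\n g_{Y_T}$ is continuous and vanishes at $0$. As long as $\n g_{Y_T}\le C_0\n{\gin}_X$, the right side of \eqref{eq:close} is strictly less than $C_0\n{\gin}_X$. By continuity, the bound in \eqref{eq:main} holds on every interval on which the solution has been constructed. In particular $\n{g(t)}_X\le\ve_1/2$ there. So Proposition \ref{prop:loc} can be applied successively at the times $0,T_0,2T_0,\dots$, and the solution is global.

\textbf{Convergence to equilibrium.} The bounds \eqref{eq:diss} and \eqref{eq:hH} now hold with $T=\infty$. In particular $Hh\in L^1((0,\infty)\times\R^6)$. By \eqref{eq:h},
\[
\pa_t(h^\#)^2+2R_g^\#(h^\#)^2=2(Hh)^\# .
\]
It follows that $h^*=\sup_{t\ge0}|h^\#|$ lies in $L^2_{x,v}$, hence in $X$ by \eqref{eq:hH}. It also follows that, for a.e.\ $(x,v)$, the integral $\int_0^\infty R_g^\#(h^\#)^2dt$ is finite and $(h^\#)^2$ has a limit as $t\to\infty$.

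Since $\rho\in L^4_{t,x}$, the set $\{\rho>\delta_0\}\subset(0,\infty)\times\R^3$ has finite measure. By Fubini's theorem, almost every characteristic spends only a finite time in it. Outside this set $R_g\ge\nu/2$. Thus $\int_0^\infty R_g^\#dt=\infty$, and the limit of $h^\#$ must be zero. Dominated convergence, with majorant $h^*$, gives $\n{h(t)}_X\to0$.

For $\glo$ we use \eqref{eq:mom}, which gives $\big|\pa_t|U|^2\big|\le2|k||U||r_1|$. The right side is integrable over $t>0$, $|k|\le1$, by \eqref{eq:diss}. Hence $\sup_t|U|^2$ is integrable over $|k|\le1$, and $|U(t,k)|^2$ has a limit for almost every such $k$. The limit is zero because $U(\cdot,k)\in L^2_t$. By dominated convergence and Bernstein's inequality, $\n{\glo(t)}_X\to0$. This completes the proof of \eqref{eq:main}.

\textbf{Continuous dependence.} Let $\gin_n\to\gin$ in $X$, all satisfying the hypotheses, and put $h_n=g_n-g$. We first show that $h_n\to0$ in $C([0,T_0];X)$. It suffices to find such a subsequence inside any given subsequence. We may therefore assume that
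\[
G_0=|\gin|+\sum_n|\gin_n-\gin|
\]
has norm at most $\ve_1$. Proposition \ref{prop:loc} then gives a single $G\in X$ with $|g_n^\#|,|g^\#|\le G$. By \eqref{eq:weakLip}, $h_n\to0$ a.e.\ along a further subsequence. Dominated convergence gives $h_n\to0$ in $Y_{T_0}$ and in $L^2_{t,x,v}$.

By \eqref{eq:diff} and \eqref{eq:sign},
\[
\sup_{t\le T_0}|h_n^\#|\le|h_n(0)|+\mathcal I_{T_0}\big(Kh_n+\Gamma^+(h_n,g_n+g)\big)+G\,\mathcal I_{T_0}a_{h_n}.
\]
The first two terms tend to zero in $X$. The third tends to zero locally in measure, because $\n{\lra v^{-3}\mathcal I_{T_0}a_{h_n}}_{L^2_{x,v}}\lesssim\n{h_n}_{L^2_{t,x,v}}$. The left side is at most $2G$, so it tends to zero in $X$.

Since $\n{g(jT_0)}_X\le\ve_1/2$ for all $j$, the argument can be repeated, and $h_n\to0$ in $C([0,T];X)$ for every $T$. Finally, let $0<\delta<\ve_0/2$ and choose $T$ with $\n{g(T)}_X\le\delta$. Then $\n{g_n(T)}_X\le2\delta$ for large $n$. Applying \eqref{eq:main} from time $T$ gives $\sup_{t\ge T}\n{h_n(t)}_X\le3C_0\delta$. Hence $h_n\to0$ in $X$ uniformly on $[0,\infty)$.
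\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} I. Ampatzoglou and T. L\'eger, Moment-preserving Young's inequality for the hard potential Boltzmann gain operator, arXiv:2505.09554.
\bibitem{Ars} D. Ars\'enio, On the global existence of mild solutions to the Boltzmann equation for small data in $L^D$, \emph{Comm. Math. Phys.} 302 (2011).
\bibitem{CP} F. Castella and B. Perthame, Estimations de Strichartz pour les \'equations de transport cin\'etique, \emph{C. R. Acad. Sci. Paris S\'er. I} 322 (1996).
\bibitem{CIP} C. Cercignani, R. Illner and M. Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.
\bibitem{CDP19} T. Chen, R. Denlinger and N. Pavlovi\'c, Local well-posedness for Boltzmann's equation and the Boltzmann hierarchy via Wigner transform, \emph{Comm. Math. Phys.} 368 (2019).
\bibitem{CDP21} T. Chen, R. Denlinger and N. Pavlovi\'c, Small data global well-posedness for a Boltzmann equation via bilinear spacetime estimates, arXiv:1907.02483.
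\bibitem{CGSZ} X. Chen, Y. Guo, S. Shen and Z. Zhang, Sharp $H^s_x$ ill-posedness of the hard-sphere Boltzmann equation, arXiv:2606.01331.
\bibitem{CH} X. Chen and J. Holmer, Well/ill-posedness bifurcation for the Boltzmann equation with constant collision kernel, arXiv:2206.11931.
\bibitem{CSZ23} X. Chen, S. Shen and Z. Zhang, Sharp global well-posedness and scattering of the Boltzmann equation, arXiv:2311.02008.
\bibitem{CSZ} X. Chen, S. Shen and Z. Zhang, Sharp global stability for the hard-sphere Boltzmann equation near equilibrium, arXiv:2610.38759.
\bibitem{DL} R. J. DiPerna and P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, \emph{Ann. of Math.} 130 (1989).
\bibitem{Duan} R. Duan, Hypocoercivity of linear degenerately dissipative kinetic equations, \emph{Nonlinearity} 24 (2011).
\bibitem{DHWY} R. Duan, F. Huang, Y. Wang and T. Yang, Global well-posedness of the Boltzmann equation with large amplitude initial data, arXiv:1603.06037.
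\bibitem{DLX} R. Duan, S. Liu and J. Xu, Global well-posedness in spatially critical Besov space for the Boltzmann equation, \emph{Arch. Ration. Mech. Anal.} 220 (2016).
\bibitem{DW} R. Duan and Y. Wang, The Boltzmann equation with large-amplitude initial data in bounded domains, arXiv:1703.07978.
\bibitem{GMM} M. P. Gualdani, S. Mischler and C. Mouhot, Factorization of non-symmetric operators and exponential $H$-theorem, \emph{M\'em. Soc. Math. Fr.} 153 (2017).
\bibitem{Guo} Y. Guo, The Boltzmann equation in the whole space, \emph{Indiana Univ. Math. J.} 53 (2004).
\bibitem{HJ} L.-B. He and J.-C. Jiang, On the Cauchy problem for the cutoff Boltzmann equation with small initial data, arXiv:2203.10756.
\bibitem{HJKLP} L.-B. He, J.-C. Jiang, J.-I. Kim, D. Lee and S. Park, A kinetic concentration criterion for large-data Boltzmann dynamics, arXiv:2610.12093.
\bibitem{HJKL} L.-B. He, J.-C. Jiang, H.-W. Kuo and M.-H. Liang, The $L^p$ estimate for the gain term of the Boltzmann collision operator and its application, arXiv:2404.05517.
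\bibitem{KS} S. Kaniel and M. Shinbrot, The Boltzmann equation. I. Uniqueness and local existence, \emph{Comm. Math. Phys.} 58 (1978).
\bibitem{Kaw} S. Kawashima, The Boltzmann equation and thirteen moments, \emph{Japan J. Appl. Math.} 7 (1990).
\bibitem{LPY} D. Lee, S. Park and S.-B. Yun, Ill-posedness of the Boltzmann-BGK model in the exponential class, arXiv:2408.08163.
\bibitem{Mou} C. Mouhot, Quantitative lower bounds for the full Boltzmann equation. I. Periodic boundary conditions, \emph{Comm. Partial Differential Equations} 30 (2005).
\bibitem{Nie} A. Niesdroy, Global well-posedness of the Boltzmann equation via bilinear estimates, arXiv:2607.10143.
\bibitem{PW} A. Pulvirenti and B. Wennberg, A Maxwellian lower bound for solutions to the Boltzmann equation, \emph{Comm. Math. Phys.} 183 (1997).
\bibitem{Qi} C. Qi, Boltzmann equation and hard sphere gas with singular initial data: well-posedness, kinetic limit, and weak stability, arXiv:2610.31570.
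\bibitem{Uka} S. Ukai, On the existence of global solutions of mixed problem for non-linear Boltzmann equation, \emph{Proc. Japan Acad.} 50 (1974).
\end{thebibliography}

\end{document}
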